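\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ro}{\mathring R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Einstein manifolds with prescribed fundamental group]{Closed Einstein manifolds with prescribed fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Einstein metric, fundamental group, Dehn filling, Schwarzschild metric, gluing method.}
\subjclass{53C25; 53C21; 57M50}

\begin{abstract}
We prove that, for each $n\geq4$, every finitely presented group is the fundamental group of a closed orientable Einstein manifold of dimension $n$. For $n\leq 7$ the group is encoded in the cusps of a hyperbolic manifold of finite volume. We fill each cusp and attach a small Schwarzschild metric along a short circle in the filling. The result is perturbed to an Einstein metric of negative scalar curvature, and the positions of the circles are used to cancel the obstructions. Higher dimensions follow by taking products.
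\end{abstract}
\maketitle

\section{Introduction}

In dimensions two and three an Einstein metric, that is, a solution of
$$\Ric_g=c\,g,\qquad c\in\R,$$
has constant sectional curvature. The fundamental group of a closed manifold which carries one is therefore of a very special kind. How strongly the equation restricts topology in higher dimensions is one of the basic problems of the subject. Several obstructions are known in dimension four and none in dimension $n\geq5$; see \cite{Be}, \cite{An2} and \cite{Le}. This paper deals with the part of the problem that concerns the fundamental group: which groups occur for closed Einstein $n$-manifolds?

For $c>0$ the group is finite by the theorem of Myers, and for $c=0$ it is virtually abelian by the theorem of Cheeger and Gromoll. So the question is mainly about $c<0$, and the recent constructions of positive Einstein metrics in \cite{Oz} and \cite{CS} do not reach it. The classical negative examples are locally symmetric spaces and the K\"ahler--Einstein metrics of Aubin \cite{Au} and Yau \cite{Ya}. Their fundamental groups are lattices and K\"ahler groups. Fine and Premoselli \cite{FP} for $n=4$, and Hamenst\"adt and J\"ackel \cite{HJ} in general, found Einstein metrics on certain branched covers of hyperbolic manifolds. The earlier result closest to ours is the following.

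\begin{theorem}[Anderson \cite{An1}, Bamler \cite{Ba}]\label{thmAB}
Let $M^n$ be a complete hyperbolic manifold of finite volume whose cusp sections are tori. Every Dehn filling of $M$ along sufficiently long simple closed geodesics of these tori carries an Einstein metric with $c<0$.
\end{theorem}

These fillings and branched covers are aspherical, so their fundamental groups are again special. We show that the Einstein equation itself imposes no restriction.

\medskip
\noindent{\bf Main Theorem:} {\it Let $\Pi$ be a finitely presented group and let $n\geq4$. There is a closed connected orientable Riemannian manifold $(N^n,G)$ with
$$\Ric_G=-(n-1)G\qquad\mbox{and}\qquad\pi_1(N)\cong\Pi.$$}

For instance, there are closed Einstein four-manifolds whose fundamental group is infinite cyclic, or free, or infinite and simple, or has unsolvable word problem. The bound on $n$ is optimal, and for a general $\Pi$ the sign of the curvature is forced. As far as we know, the statement was open even with $n$ allowed to depend on $\Pi$. It may be compared with Gompf's theorem \cite{Go} on symplectic four-manifolds.

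The analytic step is a variant of Theorem \ref{thmAB}. It kills two generators of each cusp group instead of one, and it needs no assumption on their length.

\begin{theorem}\label{thmS}
Let $M^n$, $n\geq4$, be a connected orientable complete hyperbolic manifold of finite volume whose cusp sections are tori. For each cusp $c$, let $\Lambda_c'$ be a direct summand of rank two of the cusp group $\Lambda_c\cong\Z^{n-1}$. Then the quotient of $\pi_1(M)$ by the normal closure of the groups $\Lambda'_c$ is the fundamental group of a closed orientable manifold $(N^n,G)$ with $\Ric_G=-(n-1)G$.
\end{theorem}

The proof follows the scheme by which Silva Santos \cite{SS}, building on Mazzeo and Pacard \cite{MP}, attaches Delaunay-type ends to a metric of constant $\sigma_2$-curvature. A rotationally symmetric solution with a small neck is inserted into a nondegenerate background. The linearized equation is inverted in weighted H\"older spaces, and the first spherical harmonics, which the inverse cannot control, are adjusted by translating the model. Here the model is the Riemannian Schwarzschild metric, and it is attached along a short circle instead of at a point. We join the pieces by cutoff functions, and compare the interior and exterior low modes through a flux integral.

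Several other ideas are borrowed. Balancing by fluxes goes back to the theory of constant mean curvature surfaces \cite{Ka}, and our variational reduction is of the kind used in \cite{Br}. Small black holes have been glued into static solutions with positive cosmological constant in \cite{LR} and \cite{St}. The physics literature contains the description of the Schwarzschild manifold as a surgery on a circle \cite{CG}, the twisted flat metric (\ref{melvin}) below \cite{DGGH}, and numerical black holes in the model used for Dehn filling \cite{FT}.

The second step is to realize every $\Pi$ as one of the quotients in Theorem \ref{thmS}. We let five reflections of a right-angled hyperbolic polytope act on the flags of a triangulated four-manifold. The remaining reflections are handled by colouring, as in \cite{IMM} and in Martelli's description \cite{Ma} of Ivan\v si\'c's link \cite{Iv}. Panov and Petrunin \cite{PP} realized all finitely presented groups in a related way, with torsion elements in the role played here by parabolic ones.

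The paper is arranged as follows. Section \ref{sec2} fixes notation and describes the two model solutions. In Section \ref{sec3} we compute the kernel of the linearized operator on the Schwarzschild manifold. In Section \ref{sec4} we construct $M$ from $\Pi$, fill its cusps, and prove that the exterior pieces are nondegenerate. Section \ref{sec5} contains the gluing and the proofs of both theorems. Theorem \ref{thmAB} is not used.

\section{Preliminaries}\label{sec2}

Here we collect the formulas and elementary inequalities needed later.

\subsection{Notation}
Throughout,
$$m=n-1\geq3,\qquad \nu=m-2-\tfrac14 .$$
We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The construction depends on a large integer $k$. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $k$ or on the position parameters, and $o(\cdot)$ refers to $k\to\infty$, uniformly in these parameters. Given a length scale $\rho$, we write $T=O_*(\varphi)$ if $|\nabla^jT|\lesssim\rho^{-j}\varphi$ for each $j\geq0$. On functions, $\Delta=-\nabla^*\nabla$.

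\subsection{The Einstein equation}
For a metric $g$ put $\delta=-\operatorname{div}$, $\delta^*w=\frac12\Lie_{w^\sharp}g$, $\hat h=h-\frac12(\tr h)g$ and $\B h=\delta\hat h$. Thus $\B^*w=\widehat{\delta^*w}$. Let $\Ro$ be the action of the curvature on symmetric two-tensors, with $\Ro g=\Ric$. On symmetric two-tensors and on one-forms, respectively, set
$$L=\nabla^*\nabla-2\Ro,\qquad L'=\nabla^*\nabla-\Ric .$$
We use the standard formulas (see \cite{Be})
\begin{equation}\label{lin}
(\Ric+mg)'(h)=\tfrac12Lh-\delta^*\B h+(\Ric+mg)*h,\qquad 2\,\delta\B^*=L',
\end{equation}
where $*$ denotes a contraction. The trace reversal of $\Ric_g+mg$ is
$$E(g)=\Ric_g-\tfrac12R_g\,g-\tfrac12m(m-1)g.$$
It is the $L^2$-gradient of $\mathcal A(g)=-\int(R_g+m(m-1))\,dv_g$. Since $E$ is divergence free,
\begin{equation}\label{stokes}
\int_U\langle E,\Lie_Yg\rangle=2\int_{\partial U}E(Y,\mathbf n)
\end{equation}
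for every compact domain $U$ and vector field $Y$. If $E(g)=0$, the same identity holds for the linearization $E_g'(u)$, for any $u$.

If $\Ric_g=-mg$, Koiso's Weitzenb\"ock formula \cite{Ko} gives, for compactly supported $h$,
\begin{equation}\label{koiso}
\int\langle Lh,h\rangle\geq\int m|h|^2-\langle\Ro h,h\rangle .
\end{equation}
For a positive function $\varphi$ and a compactly supported tensor $T$, expanding the integral of $\varphi^2|\nabla(T/\varphi)|^2$ gives Hardy's inequality
\begin{equation}\label{hardy}
\int|\nabla T|^2\geq\int\frac{-\Delta\varphi}{\varphi}\,|T|^2 .
\end{equation}

\begin{lemma}\label{barrier}
On a compact domain $U$, suppose that $\varphi>0$, that $-\Delta\varphi-q\varphi\geq\psi>0$, and that $\langle\nabla^*\nabla T,T\rangle\leq q|T|^2+K\psi|T|$ for a constant $K\geq0$. Then $|T|/\varphi\leq\max\{K,\sup_{\partial U}|T|/\varphi\}$.
\end{lemma}
\begin{proof}
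Let $\mu>0$ be an interior maximum value of $|T|/\varphi$. At that point Kato's inequality gives $K\psi\geq(-\Delta-q)|T|\geq\mu(-\Delta-q)\varphi\geq\mu\psi$.
\end{proof}

\subsection{Schwarzschild-type solutions}\label{models}
The Riemannian Schwarzschild metric on $\R^2\times\mathbb S^{m-1}$ is
$$S=f\,d\tau^2+f^{-1}dr^2+r^2g_{\mathbb S^{m-1}},\qquad f=1-r^{2-m},\quad r\geq1,$$
where $\tau$ has period $4\pi/(m-2)$. It is complete and Ricci flat. In isotropic coordinates $X\in\R^m$ it reads
$$S=\Big(\frac{1-v}{1+v}\Big)^2d\tau^2+(1+v)^{\frac4{m-2}}|dX|^2,\qquad v=\tfrac14|X|^{2-m}\leq1 .$$
Hence, with $|X|\asymp r$ as length scale,
\begin{equation}\label{Sexp}
S=d\tau^2+|dX|^2+|X|^{2-m}\Big(\frac{|dX|^2}{m-2}-d\tau^2\Big)+O_*(|X|^{4-2m}).
\end{equation}
The toral black hole is the complete metric on $\R^2\times\R\times\R^{m-2}$ given by
\begin{equation}\label{toral}
g_T=F\,d\theta^2+F^{-1}dr^2+r^2(dy^2+|dz|^2),\qquad F=r^2-r^{2-m},\quad r\geq1,
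\end{equation}
where $\theta$ has period $4\pi/m$. It satisfies $\Ric=-mg_T$.

In both cases take an orthonormal frame with $e_0$ angular and $e_1$ radial in $\R^2$, and with $e_2,\dots,e_m$ tangent to the other factor. The curvature operator is diagonal in this frame. With $K=0$ for $S$ and $K=-1$ for $g_T$, and with $i,j\geq2$, the sectional curvatures are
$$K_{01}=K+\frac{(m-1)(m-2)}{2r^m},\quad K_{0i}=K_{1i}=K-\frac{m-2}{2r^m},\quad K_{ij}=K+\frac1{r^m}.$$
Let $D$ be a unit traceless tensor which is a multiple of the metric on each of the two factors. Call a tensor \emph{mixed} if its only components are $h_{0i}$ and $h_{1i}$, $i\geq2$. On traceless tensors the operator $2\Ro+2K$ has the eigenvalues
\begin{equation}\label{eig}
(m-2)(m+1)r^{-m}\ \mbox{ on }D,\qquad (m-2)r^{-m}\ \mbox{ on mixed tensors},
\end{equation}
and it is negative definite on their orthogonal complement. We also record that
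\begin{align}
-\Delta_S\,r^{-p}&=\big(p(m-2-p)r^{-2}+p^2r^{-m}\big)r^{-p},\label{lapS}\\
-\Delta_{g_T}r^{-p}&=\big(p(m-p)+p^2r^{-m}\big)r^{-p}.\label{lapT}
\end{align}

\section{Interior Analysis}\label{sec3}

In this section the metric is $S$ and the length scale is $r$. We show that every decaying solution of $Lh=0$ comes from a translation. Related rigidity results appear in \cite{Kod} and, for $n=4$, in \cite{BGL}. We give a direct proof of the form we need.

\subsection{The translations}
The equation $(r^{m-1}fU')'=(m-1)r^{m-3}U$ has a solution which is smooth and positive at $r=1$, and this solution is increasing. The exponents at the regular singular point $r=\infty$ are $1$ and $1-m$. So we may normalize it by $U=r+O_*(r^{3-m})$. For $e\in\R^m$ the function $U_e=U(r)\langle e,X/|X|\rangle$ is harmonic, and we have
\begin{equation}\label{He}
\nabla U_e=e+O_*(r^{2-m}),\qquad H_e:=\nabla^2U_e=\tfrac12\Lie_{\nabla U_e}S=O_*(r^{1-m}).
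\end{equation}
Since $S$ is Ricci flat, $H_e$ is traceless and divergence free, and $LH_e=0$. Moreover $H_e(e_0,e_0)=\frac12f'U'\langle e,X/|X|\rangle$, where $f'U'>0$.

\subsection{The linearized operator about the Schwarzschild metric}
Let $\mathcal K$ be the space of symmetric two-tensors with $Lh=0$ and $|h|\lesssim r^{-\nu}$. Elliptic estimates on the local covers which unwrap $\tau$ give $h=O_*(r^{-\nu})$ for $h\in\mathcal K$. Both $\tr h$ and $\delta h$ decay and are annihilated by $\nabla^*\nabla$, so they vanish. In particular $h$ solves the linearized Ricci flat equation.

\begin{lemma}\label{lemA}
If $h\in\mathcal K$ and $\langle h,D\rangle$ has mean zero on every $\tau$-circle, then $h=0$.
\end{lemma}
\begin{proof}
Write $h=uD+h'$ with $h'\perp D$. This splitting is parallel along $e_0$ and $e_1$. As $2\nu>m-2$, the integrations by parts below have no boundary terms at infinity. We get
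$$0=\int\langle Lh,h\rangle=\int\sum_{i\geq2}|\nabla_{e_i}h|^2+I_1+I_2,$$
where
\begin{align*}
I_1&=\int(e_0u)^2+(e_1u)^2-(m-2)(m+1)r^{-m}u^2,\\
I_2&=\int|\nabla_{e_0}h'|^2+|\nabla_{e_1}h'|^2-2\langle\Ro h',h'\rangle .
\end{align*}
When $\varphi=\varphi(r)$, inequality (\ref{hardy}) holds with $\nabla_{e_1}$ in place of $\nabla$. The choice $\varphi=r^{2-m}$ gives the weight $(m-2)^2r^{-m}$. By (\ref{eig}) we conclude that $I_2\geq0$, and that equality forces $h'$ to be mixed.

For $I_1$, Wirtinger's inequality gives $\int(e_0u)^2\geq\frac14(m-2)^2\int u^2/f$. We apply (\ref{hardy}) with $\varphi=f^{1/2}r^{-p}$, which is allowed because $u=0$ at $r=1$. This gives $I_1\geq\int Ju^2$, where
$$J=\frac{(m-2)^2}{4}\,\frac{1-r^{2-2m}}{1-r^{2-m}}+\frac{p(m-2-p)}{r^2}+\frac{p(m-2)+p^2-(m-2)(m+1)}{r^m}.$$
If $m=3$, take $p=3/2$. Then $J=\frac14(1-r^{-1})(1+2r^{-1})$. If $m\geq4$, take $p=m-2$. By Cauchy's mean value theorem the first term of $J$ is at least $\frac12(m-1)(m-2)r^{-m}$, so $J\geq\frac12(m-2)(3m-11)r^{-m}$. In both cases $J>0$ for $r>1$.

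It follows that $u=0$, that $h$ is mixed, and that $\nabla_{e_i}h=0$ for $i\geq2$. Now $\nabla_{e_i}e_1=r^{-1}f^{1/2}e_i$ and $\nabla_{e_i}e_0=0$. Evaluating $\nabla_{e_i}h$ on $(e_1,e_1)$ and on $(e_0,e_1)$ therefore gives $h_{1i}=h_{0i}=0$.
\end{proof}

\begin{lemma}\label{lemB}
Let $h\in\mathcal K$ be invariant under translations and reflections in $\tau$. For some $e\in\R^m$, the components $00$ and $11$ of $h-H_e$ vanish.
\end{lemma}
\begin{proof}
The components of $h$ in the coordinates $(\tau,X)$ decay, and their Euclidean Laplacian is $O_*(r^{-m-\nu})$. Hence $h=C|X|^{2-m}+O_*(r^{3/2-m})$ for a constant matrix $C$. From $\delta h=0$ and $\tr h=0$ we get $C=0$.

The tensor $h$ is a variation of $S$ among the metrics $V^2d\tau^2+\gamma$, with $V=f^{1/2}$ at $S$. Such a metric is Ricci flat when $\Delta_\gamma V=0$ and $V\Ric_\gamma=\nabla^2V$. Put
$$\Theta=\frac{|\nabla V|^2}{(1-V^2)^{\frac{2(m-1)}{m-2}}},\qquad T=\nabla^2V+\frac{2V\,(m\,dV\otimes dV-|\nabla V|^2\gamma)}{(m-2)(1-V^2)} .$$
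Bochner's formula and the two equations give Robinson's identity (\cite{Ro}, see also \cite{AM})
$$\Delta_\gamma\Theta-\Big(\frac1V+\frac{4V}{1-V^2}\Big)\langle\nabla V,\nabla\Theta\rangle=2(1-V^2)^{-\frac{2(m-1)}{m-2}}|T|^2 .$$
For arbitrary $(V,\gamma)$ it holds up to terms linear in the two equations and their derivatives, so it can be linearized along $h$. At $S$ the function $\Theta$ is constant and $T=0$. Thus the variation of $\log\Theta$, which is
$$\psi=h_{00}-h_{11}+\frac{2f}{f'}\Big(\partial_rh_{00}+\frac{m-1}{r}h_{00}\Big),$$
solves on $\{r>1\}$ an elliptic equation with no term of order zero. At infinity $\psi=O(r^{-1/2})$. By rotational invariance, $h_{00}$ is smooth in $r$ up to $r=1$ and equals $h_{11}$ there, so $\psi=0$ at $r=1$. The maximum principle gives $\psi\equiv0$.

Since $\tr h=0$, the $00$ component of $Lh=0$ is
$$\Delta_Sh_{00}-\frac{(f')^2}{2f}(h_{00}-h_{11})+\frac{m-2}{r^m}(h_{00}+mh_{11})=0 .$$
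Eliminate $h_{11}$ using $\psi=0$ and set $v=r^mh_{00}$. The equation becomes $\Delta_Sv+f'\partial_rv=0$. A coefficient $v_l$ of $v$ along a spherical harmonic of degree $l$ therefore satisfies
$$(r^{m-1}f^2v_l')'=l(l+m-2)r^{m-3}f\,v_l .$$
A solution which is smooth at $r=1$ is determined by $v_l(1)$. If $v_l(1)>0$, it is nondecreasing. It then grows like $r^l$, because the exponents at infinity are $l$ and $2-m-l$. As $v=O(r^{3/2})$, only $l=0$ and $l=1$ occur.

For $l=0$, the spherical means are $\bar h_{00}=v_0r^{-m}$ with $v_0$ constant and, since $\psi=0$,
$$\bar h_{11}=v_0\Big(r^{-m}-\frac{2f}{(m-2)r^2}\Big).$$
The spherical mean of $(\delta h)(e_1)=0$ is
$$\bar h_{11}'+\frac{f'}{2f}(\bar h_{11}-\bar h_{00})+\frac1r(m\bar h_{11}+\bar h_{00})=0 .$$
The left side is $-2v_0r^{-3}+O(r^{-4})$, so $v_0=0$.

Thus $v$ is the regular solution with $l=1$ times a linear function of $X/|X|$. The tensors $H_e$ account for all such $v$. After subtracting one of them we have $h_{00}=0$, and then $\psi=0$ gives $h_{11}=0$.
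\end{proof}

The two lemmas yield the result of this section.

\begin{theorem}\label{kernel}
$\mathcal K=\{H_e:e\in\R^m\}$.
\end{theorem}
\begin{proof}
Given $h\in\mathcal K$, apply Lemma \ref{lemB} to its average over the translations and reflections in $\tau$. For traceless tensors, $\langle h,D\rangle$ is a multiple of $h_{00}+h_{11}$. So $h-H_e$ satisfies the hypothesis of Lemma \ref{lemA}.
\end{proof}

\section{Exterior Analysis}\label{sec4}

This section provides the background to which the Schwarzschild metrics will be attached.

\subsection{Right-angled polytopes}
For $4\leq n\leq7$ there is a right-angled polytope $P^n\subset\mathbb H^n$ of finite volume which is dual to the Gosset polytope of dimension $n$; see \cite{PV} and \cite{IMM}. Facets of $P^n$ correspond to vertices of the Gosset polytope, adjacent facets to edges, and cusps to the facets which are cross-polytopes.

The reflection group $W$ of $P^n$ is generated by one involution for each facet, with the relations that adjacent facets commute. At a cusp $C$ there are $m$ \emph{opposite pairs} $\{s_j,t_j\}$ of facets, and facets in different pairs are adjacent. The stabilizer $W_C$ is the product of the infinite dihedral groups $\langle s_j,t_j\rangle$, and each $s_jt_j$ acts on horospheres as a translation. We use the following classical descriptions.

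\begin{itemize}
\item[$n=4$.] The facets are the two-element subsets of $\Z_5$, and two of them are adjacent if they intersect. Two disjoint subsets are opposite at the cusp labelled by the element they both omit.
\item[$n=5$.] The facets are the subsets of $\Z_5$ of even size. Two of them are adjacent if their symmetric difference has two elements. Otherwise it is $i^c=\Z_5\setminus\{i\}$ for some $i$. They are then opposite at the cusp $(i,+)$ if both contain $i$, and at $(i,-)$ if neither does.
\item[$n=6$.] The facets are the $27$ lines on a cubic surface, and two of them are adjacent if they are skew. Two lines which meet lie in a unique triangle, and they are opposite at the cusp labelled by its third line. A line outside a triangle meets exactly one line of the triangle.
\item[$n=7$.] The facets are the $56$ minuscule weights of $E_7$, scaled so that $s\cdot s=3$. For $s\neq t$ we have $s\cdot t\in\{1,-1,-3\}$. The facets are adjacent if $s\cdot t=1$, and opposite at the cusp labelled $s+t$ if $s\cdot t=-1$. The $27$ facets adjacent to a given one form the configuration for $n=6$.
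\end{itemize}

Let $W_0$ be the group generated by involutions $a_i$, $i\in\Z_5$, with the relations that $a_i$ commutes with $a_{i\pm2}$.

\begin{lemma}\label{comb}
For $4\leq n\leq7$ one can choose facets $a_i$, $i\in\Z_5$, a partition of the other facets into classes of pairwise nonadjacent facets, and a set of \emph{marked} opposite pairs, with the following properties.
\begin{enumerate}
\item[i)] The facet $a_i$ is adjacent to $a_{i\pm2}$. The pairs $\{a_i,a_{i+1}\}$ are unmarked opposite pairs at five different cusps.
\item[ii)] Each cusp has at most one marked pair.
\item[iii)] Let $\mathbb F$ be the $\Z_2$-vector space with the classes as basis. Let $\pi:W\to W_0\times\mathbb F$ send $a_i$ to $a_i$ and every other facet to its class. Then $\ker\pi$ is normally generated by one element for each marked pair $\{s,t\}$. This element is $st$ if $s$ and $t$ lie in the same class, and $(st)^2$ otherwise.
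\end{enumerate}
\end{lemma}
\begin{proof}
The elements listed in iii) lie in $\ker\pi$. So it suffices to check that, once they are set equal to $1$, the members of each class become equal and central.

For $n=4$ and $n=5$ put $a_i=\{i-1,i+1\}$ and $b_i=\{i-2,i+2\}$. The pair $\{a_i,a_{i+1}\}$ lies at the cusp $i+3$, respectively $(i+3,-)$. In these dimensions no three facets are pairwise nonadjacent. Hence two opposite facets become central as soon as they are identified.

For $n=4$ take the classes $\{b_1,b_3\}$, $\{b_2,b_4\}$ and $\{b_0\}$. Mark the first two and the pair $\{a_0,b_0\}$. These lie at the cusps $2$, $3$ and $0$. The facets not adjacent to $b_0$ are $b_2$, $b_3$ and $a_0$, so $b_0$ also becomes central.

For $n=5$ take the classes $\{\emptyset\}$ and $\{b_i,(i+2)^c\}$, $i\in\Z_5$. Mark the last five, which lie at the cusps $(i-2,+)$. The facets not adjacent to $\emptyset$ are the $i^c$, so $\emptyset$ also becomes central.

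For $n=6$ write the lines in Schl\"afli's notation as $A_i$, $B_i$, $C_{ij}$, with indices $1,\dots,6$ taken modulo $6$. They are partitioned into the nine triangles
$$\{A_i,B_{i+1},C_{i,i+1}\},\quad\{C_{14},C_{26},C_{35}\},\quad\{C_{25},C_{13},C_{46}\},\quad\{C_{36},C_{15},C_{24}\}.$$
Take $(a_0,\dots,a_4)=(C_{12},C_{34},C_{15},C_{23},C_{45})$. Consecutive pairs lie at the cusps $C_{56}$, $C_{26}$, $C_{46}$, $C_{16}$, $C_{36}$, and the $a_i$ belong to five different triangles of the partition. Write each of the nine triangles as $\{s,t,u\}$, where neither $s$ nor $t$ is one of the $a_i$. The classes are the triangles with the $a_i$ removed. Mark $\{s,t\}$ and $\{s,u\}$, which lie at the cusps $u$ and $t$. Then ii) holds, and the cusp $s$ has no marked pair. In the quotient, $s=t$ commutes with $u$, and it equals $u$ unless $u$ is one of the $a_i$. Any other line is skew to $s$ or to $t$. So $s$ becomes central.

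For $n=7$ fix a facet $v$, and let $\mathcal S$ be the set of the $27$ adjacent ones. The facets are $\pm v$ and the elements of $\pm\mathcal S$. Each triangle in $\mathcal S$ satisfies $s+t+u=v$, since $|s+t+u-v|^2=0$. So the cusp labelled $u$ above is now $v-u$. On $\mathcal S$ we keep the previous choices. On $-\mathcal S$ we take as classes the negatives of the nine full triangles, and we mark the negatives of the marked pairs. Finally, pick one of the nine triangles, $\{s_0,t_0,u_0\}$, which contains no $a_i$. Add $-v$ to this class and $v$ to its negative, and mark $\{s_0,-v\}$ and $\{-s_0,v\}$. These pairs lie at the cusps $\mp(v-s_0)$, which had no marked pair, so ii) holds.

A facet $w$ outside a triangle of $\mathcal S$ and adjacent to none of its members has $w\cdot v\leq-3$, so $w=-v$. Hence the class of $-v$ becomes central, and then so does every class which is a full triangle in $\mathcal S$. The same applies to $v$ and $-\mathcal S$. The five remaining classes commute with all of $\mathcal S$ by the case $n=6$, so they become central too.
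\end{proof}

\subsection{A hyperbolic manifold associated with a group}

\begin{theorem}\label{group}
Let $\Pi$ be finitely presented and let $4\leq n\leq7$. There are $M^n$ and $\Lambda_c'$ as in Theorem \ref{thmS} such that the quotient of $\pi_1(M)$ by the normal closure of the $\Lambda'_c$ is isomorphic to $\Pi$.
\end{theorem}
\begin{proof}
Take a closed connected orientable smooth four-manifold $Q$ with $\pi_1(Q)\cong\Pi$, and triangulate it. Let $\Omega$ be the set of full flags of faces, that is, of four-simplices of the barycentric subdivision. For $0\leq i\leq4$, let $\iota_i$ be the involution of $\Omega$ which changes the $i$-dimensional face of a flag and keeps the others. Then $\iota_i$ and $\iota_j$ commute for $|i-j|\geq2$. So $a_i\mapsto\iota_i$ defines a transitive action of $W_0$ on $\Omega$.

Through $\pi$, the group $W$ acts transitively on the finite set $\Omega\times\mathbb F$, by translations on the second factor. Let $\Gamma$ be the stabilizer of a point $o$, and put $M=\Gamma\backslash\mathbb H^n$.

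A nontrivial element of finite order in $W$ is conjugate to a product of distinct, pairwise adjacent facets. Adjacent facets are never in the same class, and different $a_i$ change different faces of a flag. So such a product has no fixed point, and $\Gamma$ is torsion free. An orientation of $Q$ divides $\Omega$ into two halves which every $\iota_i$ exchanges. Together with the sum of the coordinates in $\mathbb F$, this shows that the words in $\Gamma$ have even length. Hence $M$ is an orientable manifold of finite volume.

The cusps of $M$ correspond to the double cosets $\Gamma wW_C$. The cusp group is the conjugate by $w$ of the stabilizer of $w^{-1}o$ in $W_C$. Different dihedral factors of $W_C$ change different coordinates of $\mathbb F$ and different faces of a flag. So an element of $W_C$ fixes a point only if each of its components does. A component of odd length is conjugate to a facet and has no fixed point. Therefore the cusp group is a lattice of translations, with basis
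\begin{equation}\label{basis}
w(s_jt_j)^{N_j}w^{-1},\qquad j=1,\dots,m,
\end{equation}
where $N_j$ is the length of the orbit of $w^{-1}o$ under $s_jt_j$. For a pair which is not of the form $\{a_i,a_{i+1}\}$, we have $N_j=1$ if both facets lie in one class and $N_j=2$ otherwise. For such a pair the element (\ref{basis}) lies in $\ker\pi$.

At each cusp of $P^n$ select exactly two opposite pairs, including the marked pair and the pair $\{a_i,a_{i+1}\}$ when these are present. Let $\Lambda'_c$ be spanned by the two corresponding elements (\ref{basis}). Conjugation by $W_C$ at most inverts $s_jt_j$. So the normal closure of the $\Lambda'_c$ in $\Gamma$ is generated by the elements (\ref{basis}) for all selected pairs and all $w\in W$. By Lemma \ref{comb}, those which do not come from a pair $\{a_i,a_{i+1}\}$ generate exactly $\ker\pi$.

The group $\Gamma/\ker\pi$ is the stabilizer of a flag in $W_0$. It acts freely on the Davis complex of $W_0$, which is a simply connected square complex. The quotient has vertex set $\Omega$, an edge for each orbit of each $\iota_i$, and a square for each orbit of each $\langle\iota_i,\iota_{i+2}\rangle$, $i\in\Z_5$. Dividing its fundamental group by the remaining elements (\ref{basis}) amounts to attaching a disc along each orbit of each $\langle\iota_i,\iota_{i+1}\rangle$, $i\in\Z_5$.

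We now have one two-cell for every orbit of every $\langle\iota_i,\iota_j\rangle$, $i\neq j$. These orbits correspond to the triangles of the barycentric subdivision of $Q$. So the complex is the two-skeleton of the dual cell decomposition, and its fundamental group is $\Pi$.
\end{proof}

\subsection{Filling the cusps}\label{filling}
From now on $n\geq4$ is arbitrary, and $M$ and $\Lambda_c'$ are as in Theorem \ref{thmS}. We work in all cusps at once and usually omit the index $c$. Choose disjoint cusp neighborhoods $\{0<\varrho\leq3\}\times\R^m/\Lambda$, with metric $\varrho^{-2}d\varrho^2+\varrho^2|dv|^2$. Let $\gamma_1,\dots,\gamma_m$ be a basis of $\Lambda$ such that $\gamma_1,\gamma_2$ span $\Lambda'$, and put
$$\sigma=k\gamma_1+\gamma_2,\qquad R=\frac{m|\sigma|}{4\pi}\asymp k .$$
Let $r=R\varrho$, and let $(\theta,y,z)\in\R\times\R\times\R^{m-2}$ be orthonormal coordinates for $v/R$ in which
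$$\sigma=(4\pi/m,0,0),\qquad\gamma_1=(\theta_1,a,0),\quad a>0.$$
Here
$$\theta_1=\frac{\langle\gamma_1,\sigma\rangle}{R|\sigma|}\asymp k^{-1},\qquad a=\frac{|\gamma_1\wedge\gamma_2|}{R|\sigma|}\asymp k^{-2}.$$
In these coordinates $\Lambda$ is $O(1/k)$-dense, and its projection to the $z$-space is a fixed lattice scaled by $1/R$.

On $1\leq r\leq3R$ consider the metric (\ref{toral}) with $F=r^2-\chi(r/R)r^{2-m}$. It equals $g_T$ for $r\leq R$ and is hyperbolic for $r\geq2R$. So it defines a metric $\bar g$ on the closed manifold $M_k$ obtained by Dehn filling along the primitive classes $\sigma$. We have
\begin{equation}\label{err0}
\Ric_{\bar g}+m\bar g=O_*(k^{-m})
\end{equation}
at unit scale, and the left side is supported in $R\leq r\leq2R$.

Near the core $\{r=1\}$ set $s=2\sqrt F/m$ and $\zeta=se^{im\theta/2}\in\C$. Then $g_T$ differs from $|d\zeta|^2+dy^2+|dz|^2$ by a fixed smooth invariant tensor which is $O(s^2)$. We pass to the rotating coordinate
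$$x=e^{-iby}\zeta,\qquad b=\frac{m\theta_1}{2a}\asymp k,$$
and write $X=(x,z)\in\R^m$. Now $\gamma_1$ acts by $(X,y)\mapsto(X,y+a)$. The other elements of $\Lambda$ rotate $x$ and translate $(y,z)$, so they preserve $g_E=|dX|^2+dy^2$. For $|x|\lesssim1/k$ we obtain
\begin{equation}\label{melvin}
\bar g=g_E+2b\langle ix,dx\rangle\,dy+b^2|x|^2dy^2+\mathcal R,\qquad|\partial^j\mathcal R|\lesssim k^{j-2}.
\end{equation}
The surgery will be performed on one of the $y$-circles. These are shortest at $x=0$, and this will hold the Schwarzschild metric in place.

\subsection{Nondegeneracy}
On the toral black hole, (\ref{eig}) gives $2\Ro\leq q:=2+(m-2)(m+1)r^{-m}$. By (\ref{lapT}) we can fix $r_1$ so that
\begin{equation}\label{cuspbar}
(-\Delta_{g_T}-q)r^{-p}\geq\tfrac18r^{-p}\qquad\mbox{for }r\geq r_1,\quad p\in\{\tfrac54,\tfrac32,\tfrac m2\}.
\end{equation}

\begin{theorem}\label{nondeg}
A solution of $Lh=0$ or of $L'h=0$ vanishes in each of the following cases.
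\begin{enumerate}
\item[a)] The metric is $g_T$, and $h$ is defined on $\{r>1\}$, is invariant under translations of $(y,z)$, and satisfies $|h|\lesssim r^{-3/2}$.
\item[b)] The metric is the hyperbolic metric of $M$, and $|h|\lesssim\varrho^{-3/2}$ in the cusps.
\end{enumerate}
\end{theorem}
\begin{proof}
In case a), $h$ is bounded near $\{r=1\}$. This set has codimension two and hence zero capacity, so $h$ extends across it as a smooth solution. We pass to a quotient $\R^2\times T^{m-1}$. Apply Lemma \ref{barrier} on $r_1\leq r\leq r_2$ with $\varphi=r^{-m/2}+\eta r^{-5/4}$, and let $r_2\to\infty$ and then $\eta\to0$. This gives $|h|\lesssim r^{-m/2}$.

For compactly supported $T$ we claim that
$$\int\langle LT,T\rangle\geq\int(1-r^{-m})|T|^2.$$
If $m=3$, this follows from (\ref{koiso}), since $m-q/2=2(1-r^{-3})$. If $m\geq4$, it follows from (\ref{hardy}) with $\varphi=r^{1-m}$, since $-\Delta\varphi/\varphi-q=(m-3)(1-r^{-m})$. On $M$, inequality (\ref{koiso}) gives $\int\langle LT,T\rangle\geq(m-1)\int|T|^2$. Both bounds are clear for $L'=\nabla^*\nabla+m$.

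In both cases the integral of $|h|^2$ over a shell of unit width in an end is bounded. Let $\chi_j$ be a cutoff with $|d\chi_j|\lesssim1/j$, which passes from $1$ to $0$ between the distances $j$ and $2j$ along the ends. Then $\int\langle L(\chi_jh),\chi_jh\rangle=\int|d\chi_j|^2|h|^2\lesssim1/j$, and likewise for $L'$. Hence $h=0$.
\end{proof}

\section{Gluing the metrics}\label{sec5}

We now join the pieces. We first solve the Einstein equation up to finitely many obstructions, and then remove these by choosing the positions. Three lengths are involved:
$$\ve=\frac{(m-2)a}{4\pi}\asymp k^{-2},\qquad d=k^{-5/4},\qquad\ell=\frac{c_0}{k},$$
where $c_0>0$ is a small constant independent of $k$.

\subsection{The approximate solution}
In each cusp choose a point $p_c=(\xi_c,z_c)\in\C\times\R^{m-2}$ with $|\xi_c|<2d$, and write $p=(p_c)$. Let $\rho$ be the minimum of $1$ and the Euclidean distance from $X$ to the orbit $\Lambda p_c$. For small $c_0$, the set $\{\rho\leq2\ell\}$ is the product of a ball with the $y$-circle. Outside the cusps put $\rho=1$ and $r=k$.

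Let $S_\ve$ be the metric $\ve^2S$, with isotropic coordinate $(X-p_c)/\ve$ and with $\tau=y/\ve$. The choice of $\ve$ makes the periods agree. Remove $\{\rho\leq\ve\}\cong D^m\times\mathbb S^1$ from $M_k$, and insert the region $\{\rho\leq\ve\}\cong\mathbb S^{m-1}\times D^2$ of $S_\ve$. This is a surgery on a circle in the class $\gamma_1$, and we call the resulting closed orientable manifold $N$. The filling killed $\sigma$ and, since $m\geq3$, the surgery kills exactly the normal closure of $\gamma_1$. So
\begin{equation}\label{pi1}
\pi_1(N)=\pi_1(M)/\langle\!\langle\Lambda'_c\rangle\!\rangle .
\end{equation}
On $N$ we have $\rho\geq\ve/4$. We define a metric by
$$g=\begin{cases}S_\ve+(1-\chi(\rho/\ve))(\bar g-g_E)&\mbox{for }\rho\leq\ell,\\
\bar g+\chi(\rho/\ell)(S_\ve-g_E)&\mbox{for }\rho\geq2\ve .\end{cases}$$
On $\ve\leq\rho\leq2\ell$, formulas (\ref{Sexp}) and (\ref{melvin}) give
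\begin{equation}\label{sizes}
S_\ve-g_E=O_*\big((\ve/\rho)^{m-2}\big),\qquad\bar g-g_E=O_*\big(k(\rho+d)\big).
\end{equation}
Consequently
\begin{equation}\label{err1}
\Ric_g+mg=O_*\big(\rho^{-2}(\ve/\rho)^{m-2}k(\rho+d)\big)\qquad\mbox{on }\rho\leq2\ell .
\end{equation}
Indeed, on $2\ve\leq\rho\leq\ell$ the left side consists of $m(S_\ve-g_E)$ and of cross terms between the two tensors in (\ref{sizes}). On the inner and outer cutoff regions we compare $g$ with $S_\ve$ and with $\bar g$, respectively. The curvature of $g$ is $O_*(\rho^{-2})$ everywhere, and
\begin{equation}\label{curv}
|Rm_g|\lesssim1+\rho^{-2}(\ve/\rho)^{m-2}.
\end{equation}

\subsection{Function spaces}
The manifold $N$ is collapsed, so we measure regularity after pulling back by the exponential map. For $P\in N$, let $\|T\|_{j,P}$ be the scale invariant H\"older norm
$$\sum_{i\leq j}\rho(P)^i\sup|\nabla^iT|+\rho(P)^{j+1/2}[\nabla^jT]_{1/2}$$
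on the ball in $T_PN$ whose radius is a fixed small multiple of $\rho(P)$. Schauder estimates hold on these balls with uniform constants.

\begin{definition}
Put $A=k^{1/8-\nu}$ and
$$\omega=r^{-3/2}\big((k^2\rho)^{-\nu}+A\big),\qquad\omega'=r^{-3/2}\rho^{-2}\big((k^2\rho)^{-\nu}+A\rho^{1/8}\big).$$
The norms for solutions and for right hand sides are, respectively,
$$\|T\|=\sup_P\omega(P)^{-1}\|T\|_{2,P},\qquad\|T\|'=\sup_P\omega'(P)^{-1}\|T\|_{0,P}.$$
\end{definition}

Since $A^2\leq k^{-\nu}\leq(k^2\rho)^{-\nu}+A\rho^{1/8}$ and $A\lesssim(\ve/d)^\nu$, we have
\begin{equation}\label{weights}
\omega\lesssim1,\qquad\rho^{-2}\omega^2\lesssim\omega'\leq\rho^{-2}\omega,\qquad\omega\asymp(\ve/\rho)^\nu\ \mbox{ on }\rho\leq2d .
\end{equation}
From (\ref{err0}) and (\ref{err1}) we get
\begin{equation}\label{err}
\|\Ric_g+mg\|'\lesssim k^{-7/8}+\sup_{\ve/4\leq\rho\leq2\ell}(\ve/\rho)^{1/4}k(\rho+d)\lesssim k^{-1/4}.
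\end{equation}

Fix a radial function $\chi_0\geq0$ on the Schwarzschild manifold, supported in $|X|<1$, and let $Z_e=\chi_0H_e$. By rotational symmetry we can normalize it so that $\int\langle Z_e,H_{e'}\rangle_S\,dv_S=\langle e,e'\rangle$. For $\lambda=(\lambda_c)$ with $\lambda_c\in\R^m$, let $Z_\lambda$ be the two-tensor on $N$ which equals $Z_{\lambda_c}$ on the Schwarzschild piece of the cusp $c$. It is traceless and supported where $g=S_\ve$, and $Z_\lambda=O_*(\ve^{-2}|\lambda|)$. We write $h\perp Z$ if $h$ is $L^2$-orthogonal to every $Z_\lambda$.

\subsection{Inverse for the linearized operator}

\begin{proposition}\label{linear}
Let $k$ be large. For each symmetric two-tensor $T$ of class $C^{0,1/2}$ there is a unique pair $(h,\lambda)$ with $Lh=T+Z_\lambda$ and $h\perp Z$. It satisfies
$$\|h\|+|\lambda|\lesssim\|T\|'.$$
Moreover, $\|w\|\lesssim\|L'w\|'$ for every one-form $w$.
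\end{proposition}
\begin{proof}
The problem has index zero, so only the estimate needs proof. If it fails, then by Schauder estimates there are solutions with $k\to\infty$, $\sup|h|/\omega+|\lambda|=1$ and $\|T\|'\to0$. We pass to subsequences freely. We first treat three regions by taking limits.

Near $p_c$, the tensors $\ve^{-2}h$ converge on the Schwarzschild manifold to some $h_\infty=O(r^{-\nu})$ with $Lh_\infty=Z_e$, where $e=\lim\lambda_c$. Pairing with $H_e$ and using (\ref{He}) gives $e=0$. Theorem \ref{kernel} and the orthogonality condition then give $h_\infty=0$. Thus $\lambda\to0$, and $|h|/\omega\to0$ on $\{\rho\leq\rho_0\ve\}$ for each fixed $\rho_0$.

Next, lift $h/A$ to the cover with coordinates $(\zeta,y,z)$. It converges on $\{r>1\}$ to a solution for $g_T$ which is $O(r^{-3/2})$. The limit is invariant under translations, because $\Lambda$ is $O(1/k)$-dense. Likewise, $k^{3/2}h/A$ converges on $M$ to a solution which is $O(\varrho^{-3/2})$. Both limits vanish by Theorem \ref{nondeg}. Hence $|h|/\omega\to0$ on $\{s\geq s_0,\ r\leq r_1\}$ for each fixed $s_0>0$, and also on the complement of the sets $\{\varrho<1\}$.

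Two necks remain in each cusp. On $r_1\leq r\leq R$ we use Lemma \ref{barrier} with $\varphi=Ar^{-3/2}\asymp\omega\asymp\omega'$, together with (\ref{cuspbar}). This gives $|h|/\omega\to0$ there.

On $U=\{\rho\geq\rho_0\ve,\ s\leq s_0\}$ put $t=(s^2+k^{-2})^{1/2}$ and
$$\varphi=\varphi_1+C_1\varphi_2,\qquad\varphi_1=\chi(\rho/\ell)(\ve/\rho)^\nu,\qquad\varphi_2=A(2-t^{1/8}).$$
Where $\rho\geq\ell$ we have $t\asymp\rho$, and where $\rho\leq2\ell$ we have $t\asymp1/k$. It follows that on $U$
$$\varphi\asymp\omega,\qquad\omega'\asymp\rho^{-2}(\ve/\rho)^\nu+At^{-15/8}.$$
For the flat metric, $-\Delta\rho^{-\nu}=\frac\nu4\rho^{-\nu-2}$. On $U\cap\{\rho\leq2\ell\}$, (\ref{sizes}) gives $g-g_E=O_*(c_0+\rho_0^{-1})$. The cutoff in $\varphi_1$ contributes $O(k^{2-\nu})=O(At^{-15/8})$. So, for $c_0$ small and $\rho_0$ large,
$$-\Delta_g\varphi_1\geq\tfrac\nu8\rho^{-2}(\ve/\rho)^\nu-CAt^{-15/8}\qquad\mbox{on }U,$$
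with $C$ independent of $\rho_0$ and $s_0$. In the flat $\zeta$-plane $\Delta t^{1/8}\geq\frac1{64}t^{-15/8}$. Hence $-\Delta_{\bar g}\varphi_2\geq\frac1{100}At^{-15/8}$ for $s_0$ small. Replacing $\bar g$ by $g$ changes this by $O(k^{-\nu}\rho^{-2}(\ve/\rho)^{m-2})=o(\omega')$. We can therefore fix $C_1$ so that $-\Delta_g\varphi\gtrsim\omega'$. By (\ref{curv}),
$$|Rm_g|\,\varphi\lesssim\big(\rho_0^{-1/4}+\rho^{15/8}\big)\omega' .$$
So the curvature term is absorbed once $\rho_0$ is large and $s_0$ is small. Lemma \ref{barrier} now gives $|h|/\omega\to0$ on $U$.

We have shown that $\sup|h|/\omega+|\lambda|\to0$, a contradiction. The proof for $L'$ is the same, with no $Z$. Indeed, a decaying solution of $\nabla^*\nabla w=0$ on the Schwarzschild manifold vanishes by the maximum principle.
\end{proof}

\subsection{Nonlinear analysis}
We fix the gauge variationally. With $\B$ taken with respect to $g$, set
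$$\mathcal F_p(h)=\mathcal A(g+h)+\frac12\int_N|\B h|^2\,dv_g .$$
Write $G=g+h$ and $w=\B h$. Define $\tilde E$ by requiring $\langle\tilde E,u\rangle_g\,dv_g=\langle E(G),u\rangle_G\,dv_G$ for all $u$. The critical points of $\mathcal F_p$ on $\{h\perp Z\}$ are the solutions of
\begin{equation}\label{proj}
\tilde E+\B^*w=Z_\lambda,\qquad h\perp Z.
\end{equation}

To compare $p$ with a nearby $p'$, we identify the two manifolds by the map $(X,y)\mapsto(X+\chi(\rho/d)(p'_c-p_c),y)$. On $\{\rho\leq d\}$ this is the identity of the Schwarzschild manifold. Under this identification $g$ depends smoothly on $p'$, while $Z_\lambda$ and the condition $h\perp Z$ do not depend on $p'$.

\begin{proposition}\label{nonlinear}
For large $k$, problem (\ref{proj}) has a smooth solution $(h_p,\lambda_p)$ with $\|h_p\|\lesssim k^{-1/4}$. It is the only solution for which $\|h\|$ is less than a fixed small constant, and it depends smoothly on $p$. Moreover,
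\begin{equation}\label{ebound}
\mathfrak e:=|\tilde E|+|\nabla w|+\rho^{-1}|w|\lesssim|\lambda|\,\ve^{-1}\rho^{-1}\omega .
\end{equation}
In particular, $\Ric_G=-mG$ if $\lambda_p=0$.
\end{proposition}
\begin{proof}
By (\ref{lin}), after undoing the trace reversal the equation becomes
$$\tfrac12Lh=Z_\lambda-(\Ric_g+mg)-\mathcal Q(h).$$
Here $\mathcal Q(h)$ is a sum of terms $(\Ric_g+mg)*h$, $h*\nabla^2h$, $\nabla h*\nabla h$, $Rm*h*h$ and $h*h$, with coefficients smooth in $h$. For $h_1,h_2$ of small norm, (\ref{weights}) and (\ref{err}) give
$$\|\mathcal Q(h_1)-\mathcal Q(h_2)\|'\lesssim(k^{-1/4}+\|h_1\|+\|h_2\|)\,\|h_1-h_2\| .$$
Existence, uniqueness and the bound on $h_p$ follow from Proposition \ref{linear} and the contraction principle. Smoothness follows from elliptic regularity, and smooth dependence on $p$ from the implicit function theorem.

The Bianchi identity for $G$ says that $\int\langle\tilde E,\Lie_Y(g+h)\rangle_g\,dv_g=0$ for all $Y$. Hence $\delta\tilde E=h*\nabla\tilde E+\nabla h*\tilde E$. Substitute $\tilde E=Z_\lambda-\B^*w$, and use (\ref{lin}), (\ref{weights}) and Proposition \ref{linear}. We find
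$$\|w\|\lesssim\|L'w\|'\lesssim\ve^{-1}|\lambda|+\|h\|\,\|w\|.$$
The last term can be absorbed, and (\ref{ebound}) follows.
\end{proof}

\subsection{Matching the low modes}
Fix a cusp $c$ and a unit vector $e\in\R^m$. On the hypersurface $\Sigma=\{\rho=d\}\cong\mathbb S^{m-1}\times\mathbb S^1$ define the flux
$$\Phi_c(e)=\int_\Sigma E(G)(e,\mathbf n),$$
where the outward normal and the area are those of $G$. We compute it once from the interior and once from the expansion of $G$ near $\Sigma$. Then we identify it with a derivative of
$$\mathcal J(p)=\mathcal F_p(h_p).$$

Error terms will be controlled by the estimate
\begin{equation}\label{negl}
\int_{\rho\leq2d}\frac{k^{-1/4}}{\rho}\,\mathfrak e+\int_\Sigma k^{-1/4}\,\mathfrak e+\int_{2d\leq\rho\leq2\ell}\frac{\ve^{m-2}}{\rho^{m-1}}\,\mathfrak e=o(\ve^{m-2})|\lambda| .
\end{equation}
It follows from (\ref{ebound}), since the volume element is $O(\ve\rho^{m-1})\,d\rho$. The first two terms are $\lesssim k^{-1/4}(d/\ve)^{1/4}\ve^{m-2}|\lambda|\asymp k^{-1/16}\ve^{m-2}|\lambda|$. The third is $\lesssim(\ve/d)^\nu(\log k)\,\ve^{m-2}|\lambda|$.

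\begin{lemma}\label{flux1}
$\Phi_c(e)=\ve^{m-2}\big(\langle\lambda_c,e\rangle+o(1)|\lambda|\big)$.
\end{lemma}
\begin{proof}
On $\{\rho\leq d\}$ let $Y=\ve^{-1}\nabla^SU_e$. Then $|Y|+\rho|\nabla Y|\lesssim1$, and $\frac12\Lie_YS_\ve=\ve H_e$ has norm $O(\ve^{m-2}\rho^{1-m})$. Also $Y=e+O(k^{-1/4})$ on $\Sigma$. Since $kd=k^{-1/4}$, the metrics $G$, $g$ and $S_\ve$ differ on $\{\rho\leq d\}$ by $O(k^{-1/4})$ in the scale invariant $C^1$ norm. By (\ref{stokes}), (\ref{proj}) and (\ref{negl}),
$$\Phi_c(e)=\int_{\rho\leq d}\langle Z_\lambda-\B^*w,\ve H_e\rangle+o(\ve^{m-2})|\lambda|,$$
where the integral and the operator $\B^*$ may be taken with respect to $S_\ve$. By scaling, the term with $Z_\lambda$ equals $\ve^{m-2}\langle\lambda_c,e\rangle$. As $H_e$ is traceless and divergence free, the other term equals $-\int_\Sigma\ve H_e(w,\mathbf n)$. This is covered by (\ref{negl}).
\end{proof}

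\begin{lemma}\label{flux2}
Write $e=(e',e'')\in\C\times\R^{m-2}$. There is a constant $C_m>0$ such that
$$\Phi_c(e)=-C_m\,\ve^{m-1}\big(b^2\langle\xi_c,e'\rangle+o(k^2d)\big)+o(\ve^{m-2})|\lambda| .$$
\end{lemma}
\begin{proof}
We correct $e$ to the vector field $Y=e-b\langle ie',x\rangle\partial_y$, which is closer to a Killing field of $\bar g$. By (\ref{melvin}), on $\{\rho\leq d\}\subset M_k$ we have
\begin{equation}\label{mag}
\begin{split}
\tfrac12\Lie_Y\bar g={}&b^2\langle x,e'\rangle\,dy^2-b^2\langle ix,dx\rangle\langle ie',dx\rangle\\
&-b^3|x|^2\langle ie',dx\rangle\,dy+O(k^{-1}).
\end{split}
\end{equation}
This tensor is $O(k^2d)$. On $\Sigma$ we have $Y=e+O(k^{-1/4})$. So by (\ref{negl}) we may replace $e$ by $Y$ in the flux.

Let $\eta=(\ve/d)^{m-2}$ and $u=G-\bar g$. Choose a smooth function $\phi(X)$, radial about $p_c$, which equals $(\ve/\rho)^{m-2}$ for $\rho\geq d/2$ and is $O_*(\eta)$ at scale $d$. Put
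$$u_0=\phi\,\Big(\frac{|dX|^2}{m-2}-dy^2\Big).$$
On $d/2\leq\rho\leq2d$ the size of $h$ is $O(k^{-1/4}(\ve/d)^\nu)=O(k^{-1/16}\eta)$. By (\ref{Sexp}), it follows that $u=u_0+o(\eta)$ there, in the $C^2$ norm at scale $d$. The tensor
$$\tilde u=u_0+(1-\chi(2\rho/d))(u-u_0)$$
is defined on all of $\{\rho\leq d\}\subset M_k$. It agrees with $u$ to all orders along $\Sigma$, and it is $u_0+o(\eta)$ in the same norm.

The metric $\bar g$ is Einstein in this region, so $E(G)=E'_{\bar g}(u)+O(\eta^2d^{-2})$ on $\Sigma$. The remainder, and the passage from $G$ to $\bar g$ in the normal and the area, contribute $O(\ve^{m-1}\eta/d)$ to the flux. This is $o(\ve^{m-1}k^2d)$, because $\eta\lesssim k^{-3/4}$ and $k^2d^2=k^{-1/2}$. By (\ref{stokes}), what is left is
\begin{equation}\label{bulk}
\int_{\rho\leq d}\big\langle E'_{\bar g}(\tilde u),\tfrac12\Lie_Y\bar g\big\rangle\,dv_{\bar g}.
\end{equation}
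With respect to $g_E$, the trace reversal of $u_0$ is $-\frac{m-1}{m-2}\phi\,dy^2$, which is divergence free. Since $\bar g-g_E=O_*(kd)$ at scale $d$, we get
$$E'_{\bar g}(\tilde u)=\frac{m-1}{2(m-2)}(\Delta_X\phi)\,dy^2+o(\eta d^{-2}).$$
The function $\Delta_X\phi$ is radial about $p_c$, and its integral is $-(m-2)|\mathbb S^{m-1}|\ve^{m-2}$. Using (\ref{mag}), we see that (\ref{bulk}) equals
$$-\tfrac12(m-1)|\mathbb S^{m-1}|\,a\,\ve^{m-2}b^2\langle\xi_c,e'\rangle+o(\ve^{m-1}k^2d).$$
Since $a=4\pi\ve/(m-2)$, the lemma follows.
\end{proof}

\begin{lemma}\label{flux3}
The derivative of $\mathcal J$ as $p_c$ moves in the direction $e$ is
$$\partial_e\mathcal J=-2\Phi_c(e)+o(\ve^{m-2})|\lambda| .$$
\end{lemma}
\begin{proof}
Let a dot denote this derivative, under the identification fixed before Proposition \ref{nonlinear}. Since $\dot h\perp Z$, equation (\ref{proj}) shows that $\dot h$ does not contribute. Hence
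$$\partial_e\mathcal J=\int\langle\tilde E,\dot g\rangle+O\Big(\int|w|\big(|\dot g||\nabla h|+|\nabla\dot g||h|\big)\Big).$$
Put $Y=\chi(\rho/d)e$. From the definition of $g$ we obtain
$$\dot g=\begin{cases}(1-\chi(\rho/\ve))\Lie_e\bar g=O_*(k)&\mbox{on }\rho\leq d,\\
\Lie_Y\bar g+O_*(\ve^{m-2}\rho^{1-m})&\mbox{on }d\leq\rho\leq2\ell,\end{cases}$$
and $\dot g=0$ elsewhere. On $\rho\leq d$ we have $k\leq k^{-1/4}/\rho$. On $d\leq\rho\leq2d$ we have $\Lie_Y\bar g=O_*(1/\rho)$ and $\Lie_Y\bar g=\Lie_YG+O(k^{-1/4}/\rho)$. Finally, $|h|+\rho|\nabla h|\lesssim k^{-1/4}$. So (\ref{negl}) gives
$$\partial_e\mathcal J=\int_{d\leq\rho\leq2d}\langle E(G),\Lie_YG\rangle_G\,dv_G+o(\ve^{m-2})|\lambda| .$$
By (\ref{stokes}) the integral equals $-2\Phi_c(e)$.
\end{proof}

We can now prove the two theorems stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{thmS}]
We may assume that $M$ has a cusp. An element of $\Lambda_c$ carries the metric $g$ and the space of tensors $Z_\lambda$ built at $p_c$ to those built at its image. By uniqueness in Proposition \ref{nonlinear}, $\mathcal J$ descends to a smooth function on
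$$\mathcal D=\Big\{p:\sum_c|\xi_c|^2\leq d^2\Big\}\Big/\prod_c\Lambda_c .$$
This is a closed disc bundle over a torus, so $\mathcal J$ has a minimum on it.

Lemmas \ref{flux1} and \ref{flux2}, applied in all cusps, give $|\lambda_p|\lesssim\ve k^2d\asymp d$. By Lemmas \ref{flux2} and \ref{flux3}, the derivative of $\mathcal J$ along the outward field $(\xi_c,0)_c$ at a point of $\partial\mathcal D$ is then
$$2C_m\sum_c\ve_c^{m-1}b_c^2|\xi_c|^2+o(k^{4-2m}d^2).$$
The sum is $\asymp k^{4-2m}d^2$, so this derivative is positive for large $k$. The minimum is therefore attained at an interior point $p$.

At that point, Lemmas \ref{flux1} and \ref{flux3} give $\langle\lambda_c,e\rangle=o(1)|\lambda|$ for every cusp $c$ and every unit vector $e$. Hence $\lambda_p=0$ for large $k$. By Proposition \ref{nonlinear}, the metric $G=g+h_p$ on $N$ satisfies $\Ric_G=-(n-1)G$. The fundamental group of $N$ is given by (\ref{pi1}).
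\end{proof}

\begin{proof}[Proof of the Main Theorem]
For $4\leq n\leq7$ we combine Theorems \ref{group} and \ref{thmS}.

For $n\geq8$ write $n=n_0+2j$, with $n_0\in\{4,5\}$ and $j\geq2$. A smooth hypersurface of degree $j+3$ in $\mathbb{CP}^{j+1}$ is simply connected, by the Lefschetz theorem, and its canonical bundle is ample. By \cite{Au} and \cite{Ya}, a compact complex manifold with ample canonical bundle has a K\"ahler--Einstein metric of negative scalar curvature. Rescale this metric, and the example of dimension $n_0$, so that both have Einstein constant $-(n-1)$. Their product has the required properties.
\end{proof}

\end{document}
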